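\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ds}{\mathsf{d}}
\newcommand{\ep}{\epsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
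\DeclareMathOperator{\Op}{Op}

\title[Vlasov equilibria up to the collisional time]{Casimir inequalities and the lifetime of Vlasov equilibria up to the collisional time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Casimir functionals of the Lie--Poisson bracket are the basis of the stability theory of the Vlasov equation. They are not conserved by the underlying $N$-particle system, and kinetic theory predicts that collisions destroy them at times of order $N$. We prove that they constrain the particle system, as inequalities, up to time $N^{1-\ep}$, and that the exponent $1$ is sharp. The result concerns the $N$-body Schr\"odinger equation on the torus, without noise, with smooth interaction of either sign and bounded group velocity. It is uniform in $\hbar$ down to any negative power of $N$, and it needs no stability or regularity of the initial density. As a consequence, the joint mean-field and classical limit toward Arnold-stable Vlasov equilibria holds uniformly on $[0,N^{1-\ep}]$. For quadratic kinetic energy we reach time $N^{2/3-\ep}$. The proof uses the $N$-uniform bracket of mean-field observables to write the many-body propagator as a superposition of one-particle motions with small total weight.
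\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

For how long does a system of $N$ particles obey the constraints that come from the Hamiltonian structure of its mean-field limit? We study this question for the \emph{Vlasov equation}
\begin{equation}\label{eq:Vl}
\partial_t f+\nabla\omega(\xi)\cdot\nabla_q f-\nabla(V+W*\rho)\cdot\nabla_\xi f=0,\qquad \rho=\int_{\R^d} f\,d\xi,
\end{equation}
on the phase space $\D=\T^d\times\R^d$, where $\T=\R/2\pi\Z$. Here $\omega$ is the kinetic energy, $V$ is an external potential and $W$ is an even pair potential. Equation \eqref{eq:Vl} is Hamiltonian for a Lie--Poisson bracket \cite{Mor,MW}, with energy
\begin{equation}
\Hc(f)=\int_\D(\omega(\xi)+V(q))\,df+\frac12\iint_{\D^2}W(q-q')\,df\,df .
\end{equation}
The bracket is degenerate: every functional $\int G(f)$ is a \emph{Casimir}. Consequently, the solution with datum $f_0$ and all its weak limits lie in
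\begin{equation}\label{eq:K}
\Kc(f_0)=\Big\{g\ge0:\ \int_\D g=1,\quad \int_\D(g-s)_+\le\int_\D(f_0-s)_+\ \text{ for all }s>0\Big\}.
\end{equation}
We call the conditions in \eqref{eq:K} the \emph{Casimir inequalities}. They include the bound $g\le\|f_0\|_\infty$ on which Lynden-Bell's theory of violent relaxation rests \cite{LB}. A density that minimizes $\Hc$ on its own set $\Kc$ is \emph{Arnold-stable}, and this principle is the main source of nonlinear stability theorems for plasmas and galaxies \cite{Gar,Arn,HMRW,LMR}.

Equation \eqref{eq:Vl} is the mean-field limit of Newton's equations \cite{BH,Dob}. It is also the joint limit $N\to\infty$, $\hbar\to0$ of the Schr\"odinger dynamics generated by
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N\big(\omega(p_j)+V(x_j)\big)+\frac1{2N}\sum_{i,j=1}^N W(x_i-x_j),\qquad p_j=-i\hbar\nabla_{x_j};
\end{equation}
see \cite{NS,Spo,GP}, and \cite{DRS} for relativistic $\omega$. Miller, Nahmod, Pavlovi\'c, Rosenzweig and Staffilani \cite{MNPRS} derived the Lie--Poisson structure itself from the Newtonian problem. They proposed using such geometric information to learn something new about the dynamics, and they singled out the joint limit as a next step.

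The Casimirs are a natural test of this proposal, because the particle system does not conserve them. According to the Lenard--Balescu theory \cite{Len,Bal}, collisions drive the system toward thermal equilibrium on the time scale $t\sim N$. Until then, a stable Vlasov equilibrium should persist as a \emph{quasi-stationary state}; see the survey \cite{CDR}.

Rigorous results stop far short of this scale, even for smooth $W$. Gr\"onwall estimates reach times of order $\log N$, and near unstable equilibria the mean-field approximation does fail at such times \cite{HN}. For Newtonian particles near stable equilibria, Caglioti and Rousset \cite{CR1,CR2} obtained a small power of $N$, namely $N^{1/8}$ for the Hamiltonian mean field (HMF) model. Theirs is the work closest to ours. Duerinckx and Saint-Raymond \cite{DSR} identified the first collisional correction in a linearized setting, again up to a small power of $N$. Thermal states and many-body ground states are a separate case, since they are protected by the exactly conserved energy and entropy. Apart from these, we know of no result for the nonlinear problem without noise that approaches $t\sim N$.

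There is a heuristic reason for this gap. Force fluctuations of size $N^{-1/2}$ displace a particle by a distance of order one within a time $N^{1/3}$. After that time, the particles no longer follow Vlasov characteristics.

\subsection{Informal description of main results}

We reach the collisional time scale for the dynamics generated by \eqref{eq:HN}. The following summary omits the hypotheses on the initial state, which allow both tensor products and fermionic states. Precise statements are in Section \ref{sec:blue}.

\begin{theorem}[Informal statement]\label{thm:inf}
Let $V,W$ be smooth and $\hbar\ge N^{-A}$, with $A$ arbitrary. Suppose that $\omega$ has bounded derivatives, as does $\sqrt{1+|\xi|^2}$.
\begin{description}
\item[Propagator] Up to an error smaller than any power of $N$, the propagator $e^{-itH_N/\hbar}$ is a superposition of product unitaries $U^{\otimes N}$ with total weight at most $\exp(N^\ep(1+t))$.
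\item[Casimirs] For every initial density $f_0$ of compact support, the empirical measure is close to $\Kc(f_0)$ with overwhelming probability at each time $t\le N^{1-\ep}$.
\item[Sharpness] This conclusion can fail at a time $t\le CN$.
\item[Equilibria] If $f_0$ is Arnold-stable, the empirical measure converges to the set of minimizers as $N\to\infty$, $\hbar\to0$, uniformly for $t\le N^{1-\ep}$. For repulsive interactions there is an explicit rate.
\end{description}
For $\omega=|\xi|^2/2$, the statements on Casimirs and equilibria hold for $t\le N^{2/3-\ep}$.
\end{theorem}

The statement on Casimirs applies to unstable data. The geometry of the Vlasov bracket therefore governs the particle system long after the Vlasov solution has ceased to describe it. We also treat Vlasov--Poisson equilibria with a polynomial cutoff in the Coulomb potential. A classical version of the argument gives the lifetime $N^{2/7-\ep}$ for Newtonian systems such as the HMF model.

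\subsection{Method of proof}

We do not follow the solution. A smooth mean field is described by about $N^\ep$ numbers per unit of time, so there are only about $\exp(N^\ep t)$ distinguishable field histories. In any one prescribed field, the particles move independently by a volume-preserving motion. A violation of the Casimir inequalities then has probability $e^{-cN}$. For $t\ll N^{1-\ep}$ we can afford a sum over \emph{all} histories, self-consistent or not. A similar count is behind the bandwidth limit in stochastic cooling \cite{vdM}.

In classical mechanics, the field must be specified with exponential precision, because trajectories separate exponentially. This spoils the count. In quantum mechanics, errors only add up, but the field is an operator and has no history. We produce the histories by splitting the propagator into short steps and applying a Hubbard--Stratonovich transformation \cite{Str,Hub} to each interaction step.

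The number of steps is the crucial quantity, and here the Hamiltonian structure enters. In \cite{MNPRS}, the brackets of mean-field observables have a limit as $N\to\infty$, and the empirical measure is a Poisson map. The quantum form of these facts shows that an iterated commutator of the kinetic and potential parts of $H_N/\hbar$ contains only \emph{one} factor $N/\hbar$, whatever its length. A splitting formula of high order \cite{Suz,Yos}, with a commutator error bound as in \cite{DT,CSTWZ}, then needs only $N^\ep$ steps per unit of time. Measuring an operator by the total weight of a decomposition into simple ones is an idea familiar from the simulation of quantum circuits \cite{Bra}.

\subsection{Future directions}

Three limitations should be stated. First, we do not obtain the exponent $1$ for quadratic kinetic energy, since a few fast particles could enlarge the bandwidth of the field. Second, we do not obtain it at $\hbar=0$. Third, we do not treat the Coulomb potential without cutoff. For Newtonian particles in three dimensions, that problem is open even on bounded time intervals; see \cite{DJ,NN}. Beyond these lies the derivation of the Lenard--Balescu equation at $t\sim N$, which requires computing the superposition and not only bounding its weight.

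\section{Blueprint of the paper}\label{sec:blue}

This section contains the definitions and the precise statements. A table of notation is at the end of the paper.

\subsection{The $N$-particle Hamiltonian}

Let $\h=L^2(\T^d)$ and let $H_N$ act on $\h^{\otimes N}$. We fix $A,R\ge1$ and assume throughout that
\[
N^{-A}\le\hbar\le1 .
\]
The functions $\omega,V$ are real and smooth, and $W=\sum_{k\in\Z^d}\hat W_ke^{ik\cdot x}$ is real and even. We consider three cases, each with its own function $\Lambda(t)$.
\begin{enumerate}
\item[(a)] \emph{Bounded velocity.} $W$ is smooth, and all derivatives of $\omega$ of order at least one are bounded. Set $\Lambda(t)=1+t$.
\item[(b)] \emph{Quadratic kinetic energy.} $W$ is smooth and $\omega=|\xi|^2/2$. Set $\Lambda(t)=(1+t)^{3/2}$.
\item[(c)] \emph{Truncated Coulomb potential.} Here $d=3$, $\omega$ is as in (a), and $\hat W_k=|k|^{-2}\mathbf 1_{0<|k|\le K_N}$ with $1\le K_N\le N$. Set $\Lambda(t)=K_N^5(1+t)$.
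\end{enumerate}
Constants, and the meaning of ``$N$ large'', may depend on $d,A,R,\omega,V$, on $W$ in cases (a) and (b), and on the exponents $\ep,B$ below. They do not depend on $\hbar$, $t$ or $K_N$. Unless stated otherwise, they do not depend on the initial data.

\subsection{States and the empirical measure}

Let $\chi(x)=c_\hbar\prod_{a=1}^d(1+\cos x_a)^{\lfloor1/\hbar\rfloor}$, normalized in $\h$. For $z=(q,\xi)\in\D$, let $[\xi]$ be a point of $\hbar\Z^d$ nearest to $\xi$. We define coherent states and Toeplitz operators by
\[
\varphi_z(x)=\chi(x-q)e^{i[\xi]\cdot x/\hbar},\qquad \Op(\phi)=(2\pi\hbar)^{-d}\int_\D\phi(z)|\varphi_z\rangle\langle\varphi_z|\,dz .
\]
Let $f_0$ be a probability density supported in $\{|\xi|\le R\}$, possibly depending on $N$. Set
\[
\gamma=\int_\D f_0(z)|\varphi_z\rangle\langle\varphi_z|\,dz,\qquad \Pi=\mathbf 1_{|p|\le R+2\sqrt d},
\]
so that $\Tr\gamma=1$ and $\Pi\gamma=\gamma$.

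\begin{definition}\label{def:adm}
A permutation-invariant density operator $\Gamma_N$ on $\h^{\otimes N}$ is \emph{admissible for $f_0$} if
\begin{equation}\label{eq:adm}
\Tr[\Gamma_Nb^{\otimes N}]\le N\exp\big(N\Tr[(b-1)\gamma]\big)\qquad\text{for all bounded }b\ge0\text{ on }\h.
\end{equation}
\end{definition}

The state $\gamma^{\otimes N}$ is admissible. If $N(2\pi\hbar)^d\|f_0\|_\infty\le1$, so is the normalized $N$-particle component of the fermionic quasi-free state with one-particle density $N\gamma$; see Lemma \ref{lem:adm}. This includes the usual fermionic scaling $\hbar\sim N^{-1/d}$.

Put $\Gamma_N^t=e^{-itH_N/\hbar}\Gamma_Ne^{itH_N/\hbar}$. Let $Z=(z_1,\dots,z_N)$ be a random point of $\D^N$ with the Husimi density
\begin{equation}\label{eq:hus}
(2\pi\hbar)^{-dN}\ip{\varphi_Z,\Gamma_N^t\varphi_Z},\qquad\varphi_Z=\varphi_{z_1}\otimes\cdots\otimes\varphi_{z_N}.
\end{equation}
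The \emph{empirical measure} at time $t$ is $\mu_N^t=\frac1N\sum_j\delta_{z_j}$. We write $\ip{\phi,\mu}=\int\phi\,d\mu$. Narrow convergence of probability measures is metrized by
\[
\ds(\mu,\mu')=\sum_{m\ge1}2^{-m}|\ip{\theta_m,\mu-\mu'}|,
\]
where $(\theta_m)$ is a fixed sequence of Lipschitz functions that is dense in the unit ball of $C_0(\D)$.

\subsection{The propagator and the one-particle group}

The unitary group of $\h$ is the quantum counterpart of the group of canonical transformations of $\D$. Our first theorem compares the interacting dynamics with the diagonal action of this group.

\begin{theorem}\label{thm:dec}
Let $\ep,B>0$, let $N$ be large, and let $0\le t\le N$. There are an integer $m$, a continuous family $(U_y)_{y\in\R^m}$ of unitaries on $\h$, and a complex function $\nu\in L^1(\R^m)$ such that
\[
\Big\|\Big(e^{-itH_N/\hbar}-\int_{\R^m}U_y^{\otimes N}\nu(y)\,dy\Big)\Pi^{\otimes N}\Big\|\le N^{-B},\qquad\log\|\nu\|_{L^1}\le N^\ep\Lambda(t).
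\]
In cases (a) and (c), the factor $\Pi^{\otimes N}$ may be omitted.
\end{theorem}

\subsection{The Casimir inequalities}

For $\ep>0$, set
\begin{equation}\label{eq:delta}
\delta_N(t)=\big(N^{\ep-1}\Lambda(t)\big)^{1/2}.
\end{equation}

\begin{theorem}\label{thm:cas}
Let $\ep,B>0$, let $N$ be large, and let $\Gamma_N$ be admissible for $f_0$. Let $t\ge0$, and let $\phi_1,\dots,\phi_M:\D\to[-1,1]$ be measurable, with $M\le N$. With probability at least $1-N^{-B}$, there is a $g\in\Kc(f_0)$ such that
\[
\max_{1\le m\le M}|\ip{\phi_m,\mu_N^t-g}|\le\delta_N(t).
\]
\end{theorem}

In case (a), the error tends to zero uniformly for $t\le N^{1-2\ep}$. The exponent $1$ cannot be raised.

\begin{proposition}\label{prop:sharp}
Let $d=2$ and $\hbar=N^{-100}$. There are $\omega,V,W$ as in case (a), and constants $c,C>0$, with the following property. For each large $N$, there are a density $f_0$ supported in $\{|\xi|\le3\}$, a function $\phi:\D\to[0,1]$ and a time $t\le CN$ such that, for $\Gamma_N=\gamma^{\otimes N}$,
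\[
\E\ip{\phi,\mu_N^t}\ge\sup_{g\in\Kc(f_0)}\ip{\phi,g}+c .
\]
\end{proposition}

\subsection{From Casimir inequalities to Vlasov equilibria}

In this subsection we also assume that $\omega(\xi)\to+\infty$ as $|\xi|\to\infty$. The first result allows interactions of either sign.

\begin{theorem}\label{thm:stab}
Let $\kappa<1$ in case (a), or $\kappa<2/3$ in case (b). Let $f_*$ be a probability density that minimizes $\Hc$ on $\Kc(f_*)$, and let $\mathcal S$ be the set of all minimizers of $\Hc$ on $\Kc(f_*)$. Let $\Gamma_N$ be admissible for densities $f_{0,N}$, supported in $\{|\xi|\le R\}$, with $f_{0,N}\to f_*$ in $L^1$. If $\hbar\to0$ as $N\to\infty$, then
\[
\lim_{N\to\infty}\ \sup_{0\le t\le N^\kappa}\E\,\ds(\mu_N^t,\mathcal S)=0 .
\]
\end{theorem}

When $\mathcal S=\{f_*\}$, this is propagation of chaos for the Husimi densities, uniformly on $[0,N^\kappa]$. In general $\mathcal S$ may be larger; for instance, it contains the translates of $f_*$ when $V=0$.

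For repulsive interactions we obtain a rate. Put $W_\infty=W$ and $r_N=\hbar$ in cases (a) and (b). In case (c), let $W_\infty=\sum_{k\ne0}|k|^{-2}e^{ik\cdot x}$ be the Coulomb potential and put $r_N=\hbar K_N^3+K_N^{-1/2}$.

\begin{theorem}\label{thm:rate}
Assume that $\hat W_k\ge0$ for $k\neq0$. Let $f_0$ be a probability density of the form
\[
f_0=F(e),\qquad e=\omega+V+W_\infty*\rho_0,\qquad\rho_0=\int f_0\,d\xi,
\]
where $e$ is continuous and $F$ is Lipschitz, nonincreasing, and zero for large arguments. Let $\Gamma_N$ be admissible for $f_0$. For every $\ep>0$ there is a constant $C$, depending also on $f_0$ and $F$, such that for large $N$ and all $t\ge0$,
\[
\sup_{|\phi|\le1}\E\,|\ip{\phi,\mu_N^t-f_0}|\le C\big(r_N+\delta_N(t)\big)^{1/2}.
\]
\end{theorem}

In particular, the one-particle Husimi density is close to $f_0$ in $L^1$. In case (c), take $K_N=N^b$ with $b>0$ small, and $\hbar\le N^{-4b}$. The theorem then derives the stationary Vlasov--Poisson solution $f_0$ uniformly for $t\le N^{1-5b-2\ep}$.

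Finally, we record what the counting argument gives at $\hbar=0$.

\begin{proposition}\label{prop:newton}
Let $\omega=|\xi|^2/2$, and let $V,W$ be trigonometric polynomials. Let $\mu_N^t$ be the empirical measure of the Newtonian system with Hamiltonian \eqref{eq:HN}, started from independent points with density $f_{0,N}$ supported in $\{|\xi|\le R\}$. If $t_N=o(N^{2/7})$, then $\ds(\mu_N^{t_N},\Kc(f_{0,N}))\to0$ in probability. Theorem \ref{thm:stab} holds for this system with any $\kappa<2/7$.
\end{proposition}

\subsection{Organization of paper}

Section \ref{sec:back} collects facts on coherent states and splitting formulas. Section \ref{sec:N} proves Theorem \ref{thm:dec}. Section \ref{sec:cas} proves Theorem \ref{thm:cas} and Proposition \ref{prop:sharp}. Section \ref{sec:flows} proves the remaining results.

\section{Background material}\label{sec:back}

\subsection{Coherent states}

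The function $\chi$ is even and has degree at most $1/\hbar$ in each variable. The bound $\cos(s/2)\le e^{-s^2/8}$ on $[-\pi,\pi]$ gives
\begin{equation}\label{eq:mom}
\|x^\alpha p^\beta\chi\|_{L^2([-\pi,\pi]^d)}\le C_{\alpha\beta}\hbar^{(|\alpha|+|\beta|)/2}.
\end{equation}
Parseval's identity gives $\Op(1)=1$, so \eqref{eq:hus} is a probability density. More generally,
\begin{equation}\label{eq:Op}
\Op(a(q))=(a*\sigma_1)(x),\qquad\Op(a(\xi))=(a*\sigma_2)(p).
\end{equation}
Here $\sigma_1=\chi^2$, and $\sigma_2$ is the momentum distribution of $\chi$ convolved with the uniform measure on $[-\hbar/2,\hbar/2]^d$. Both are even probability measures with second moment $O(\hbar)$, and $\sigma_2$ has uniformly bounded support. Hence $\|a*\sigma_i-a\|_\infty\le C\hbar\|\nabla^2a\|_\infty$. In the same way,
\begin{equation}\label{eq:exp}
|\ip{\varphi_z,a(x)\varphi_z}-a(q)|\le C\hbar\|\nabla^2a\|_\infty,\qquad|\ip{\varphi_z,a(p)\varphi_z}-a([\xi])|\le C\hbar\|\nabla^2a\|_\infty .
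\end{equation}

\begin{lemma}\label{lem:adm}
The two states described after Definition \ref{def:adm} are admissible for large $N$. Every admissible state satisfies $\Pi^{\otimes N}\Gamma_N=\Gamma_N$.
\end{lemma}

\begin{proof}
For $\gamma^{\otimes N}$, the left side of \eqref{eq:adm} equals $(1+\Tr[(b-1)\gamma])^N$, and the bound follows.

In the fermionic case, $N\gamma\le1$ has finite rank. Let $\Gamma^{(n)}$ be the $n$-particle components of the quasi-free state. Then
\[
\sum_n\Tr[\Gamma^{(n)}b^{\otimes n}]=\det\big(1+N\gamma^{1/2}(b-1)\gamma^{1/2}\big)\le\exp\big(N\Tr[(b-1)\gamma]\big).
\]
The particle number is a sum of independent Bernoulli variables, with mean $N$ and variance at most $N$. If the mean of such a sum is an integer, it is a most likely value \cite{Dar}. Chebyshev's inequality therefore gives $\Tr\Gamma^{(N)}\ge cN^{-1/2}\ge1/N$, which proves \eqref{eq:adm}.

For the last claim, take $b=1+s(1-\Pi)$ in \eqref{eq:adm}. This gives $(1+s)\Tr[\Gamma_N(1-\Pi^{\otimes N})]\le N$ for every $s>0$.
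\end{proof}

For a unitary $U$ on $\h$, let $\PP_U$ be the Husimi law of $U^{\otimes N}\Gamma_N(U^*)^{\otimes N}$, and set
\[
f_U(z)=(2\pi\hbar)^{-d}\ip{\varphi_z,U\gamma U^*\varphi_z}.
\]
The first assertion of the next lemma is a form of the Berezin--Lieb inequality.

\begin{lemma}\label{lem:prod}
We have $f_U\in\Kc(f_0)$. If $\Gamma_N$ is admissible, $|\phi|\le1$ and $0<\delta\le2$, then
\[
\PP_U\Big(\Big|\frac1N\sum_j\phi(z_j)-\ip{\phi,f_U}\Big|\ge\delta\Big)\le2Ne^{-N\delta^2/4}.
\]
\end{lemma}

\begin{proof}
We have $f_U(z)=\int k(z,z')f_0(z')\,dz'$ with $k(z,z')=(2\pi\hbar)^{-d}|\ip{\varphi_z,U\varphi_{z'}}|^2$. Since $\Op(1)=1$, this kernel has integral one in each variable. Jensen's inequality gives $f_U\in\Kc(f_0)$.

For $|s|\le1$, apply \eqref{eq:adm} with $b=U^*\Op(e^{s\phi})U$. This gives
\[
\E_U\,e^{s\sum_j\phi(z_j)}\le N\exp\big(N\ip{e^{s\phi}-1,f_U}\big)\le N\exp\big(Ns\ip{\phi,f_U}+Ns^2\big).
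\]
Now use Markov's inequality with $s=\pm\delta/2$.
\end{proof}

\subsection{Splitting formulas}

We use the following theorem of Suzuki \cite{Suz} and Yoshida \cite{Yos}. For every $r\ge1$ there are real numbers $a_1,b_1,\dots,a_s,b_s$ such that
\begin{equation}\label{eq:formal}
S(\tau):=e^{\tau a_1X}e^{\tau b_1Y}\cdots e^{\tau a_sX}e^{\tau b_sY}=e^{\tau(X+Y)}+O(\tau^{r+1})
\end{equation}
as formal power series in two noncommuting variables $X,Y$. For bounded operators, the next lemma is in \cite{CSTWZ}. We repeat the short argument because our $X$ may be unbounded.

\begin{lemma}\label{lem:split}
On $L^2(\T^{dN})$, let $iX$ be a real Fourier multiplier of polynomial growth, and let $iY$ be multiplication by a real smooth function. Suppose that
\[
\|[Z_0,[Z_1,\dots,[Z_{r-1},Z_r]\dots]]\|\le\alpha\qquad\text{for all }Z_0,\dots,Z_r\in\{X,Y\}.
\]
Then $\|S(\tau)-e^{\tau(X+Y)}\|\le C_r\alpha\tau^{r+1}$ for $\tau\ge0$, where $C_r$ depends only on $r$.
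\end{lemma}

\begin{proof}
We compute on $C^\infty(\T^{dN})$, which is preserved by $X$, $Y$ and their groups. Write $S(\tau)=e^{\tau Q_1}\cdots e^{\tau Q_{2s}}$, where each $Q_l$ is a real multiple of $X$ or $Y$. Then $S'=GS$, with
\[
G(\tau)=\sum_l e^{\tau Q_1}\cdots e^{\tau Q_{l-1}}\,Q_l\,e^{-\tau Q_{l-1}}\cdots e^{-\tau Q_1}.
\]
We expand the conjugations from the inside out. Suppose that a term $\tau^nL$ has been produced, where $n<r$ and $L$ is an iterated commutator of length $n+1$. Taylor's formula gives
\[
\tau^ne^{\tau Q}Le^{-\tau Q}=\sum_{j<r-n}\frac{\tau^{n+j}}{j!}\operatorname{ad}_Q^jL+\mathcal R,\qquad\|\mathcal R\|\le\tau^r\|\operatorname{ad}_Q^{r-n}L\|\le C_r\alpha\tau^r.
\]
The remainders are not expanded further, and the remaining unitary conjugations do not change their norms. Thus $G(\tau)$ is a polynomial of degree less than $r$, plus an operator of norm at most $C_r\alpha\tau^r$. The polynomial is the truncation of the formal series $S'S^{-1}$, which equals $X+Y$ by \eqref{eq:formal}. Duhamel's formula completes the proof.
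\end{proof}

\section{$N$-particle geometric structure}\label{sec:N}

We first prove a version of Theorem \ref{thm:dec} for band-limited potentials, and then reduce the three cases to it.

\subsection{Iterated brackets of mean-field observables}

For an operator $a$ on $\h$, write $\bar a=\frac1N\sum_ja_j$. Let $e_k$ be multiplication by $e^{ik\cdot x}$. Then $H_N=N(\Ac+\Bc)$, where
\[
\Ac=\overline{\omega(p)},\qquad\Bc=\sum_k\hat V_k\,\bar e_k+\frac12\sum_k\hat W_k\,\bar e_k\bar e_{-k}.
\]
We use the rescaled bracket $\{X,Y\}_N=\frac N{i\hbar}[X,Y]$. It obeys the Leibniz rule, and
\begin{equation}\label{eq:morph}
\{\bar a,\bar b\}_N=\overline{\{a,b\}_1}.
\end{equation}
This is the quantum analogue of the Poisson property of the empirical measure map in \cite{MNPRS}.

In this subsection and the next, we assume that $V,W$ contain only frequencies $|k|\le K$ and that
\begin{equation}\label{eq:KP}
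\sum_k(|\hat V_k|+|\hat W_k|)\le c_0P,\qquad\|\nabla^m\omega\|_\infty\le c_mP\quad(m\ge1),
\end{equation}
where $1\le K,P\le N^2$. Constants may depend on $(c_m)$, but not on $K$ or $P$.

\begin{lemma}\label{lem:br}
For $n\ge2$ and $Z_1,\dots,Z_n\in\{\Ac,\Bc\}$,
\[
\|\{Z_1,\{Z_2,\dots,\{Z_{n-1},Z_n\}_N\dots\}_N\}_N\|\le C_n(KP)^n .
\]
\end{lemma}

\begin{proof}
Let $n'$ of the $Z_i$ be equal to $\Ac$. Expand each $\Bc$ into monomials $\bar e_k$ and $\bar e_k\bar e_{-k}$. The absolute values of the resulting coefficients sum to at most $(c_0P)^{n-n'}$.

Fix a choice of monomials. By the Leibniz rule and \eqref{eq:morph}, the iterated bracket is a sum of at most $C_n$ products of averages $\bar a$. Each $a$ is either some $e_k$, or an iterated one-particle bracket of the operators $\omega(p)$ and $e_k$. Each product contains $n-1$ one-particle brackets in total and $n'$ copies of $\omega$. Every copy of $\omega$ is inside a bracket.

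Put $D_kb(\xi)=\hbar^{-1}(b(\xi+\hbar k)-b(\xi))$. Then
\[
\{\omega(p),e_lb(p)\}_1=-ie_l\,(bD_l\omega)(p),\qquad\{e_k,e_lb(p)\}_1=ie_{k+l}\,(D_kb)(p).
\]
Moreover, $\|\nabla^mD_kb\|_\infty\le|k|\,\|\nabla^{m+1}b\|_\infty$, and all frequencies that occur have length at most $nK$. By induction, an operator $a$ with $j\ge1$ brackets and $j'$ copies of $\omega$ has the form $e_lb(p)$, where $\|\nabla^mb\|_\infty\le C_{m,n}K^jP^{j'}$ for all $m\ge0$. Since $\|\bar a\|\le\|a\|$, each product has norm at most $C_nK^{n-1}P^{n'}$.
\end{proof}

\subsection{Decomposition of the propagator}

\begin{proposition}\label{prop:band}
Assume \eqref{eq:KP}. Let $0<\eta\le1$, $B>0$ and $0\le t\le N$, and let $N$ be large. Then $e^{-itH_N/\hbar}$ is within $N^{-B}$ in operator norm of an integral $\int U_y^{\otimes N}\nu(y)\,dy$ as in Theorem \ref{thm:dec}, with
\[
\log\|\nu\|_{L^1}\le C(1+tKPN^\eta)K^d\log N .
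\]
\end{proposition}

\begin{proof}
Set $X=\frac N{i\hbar}\Ac$ and $Y=\frac N{i\hbar}\Bc$, so that $e^{-itH_N/\hbar}=e^{t(X+Y)}$. An iterated commutator of $X$ and $Y$ equals $N/(i\hbar)$ times the corresponding iterated bracket of $\Ac$ and $\Bc$. Let $J=1+\lfloor tKPN^\eta\rfloor$ and $\tau=t/J$, so that $KP\tau\le N^{-\eta}$. Lemmas \ref{lem:split} and \ref{lem:br} and unitarity give
\[
\|e^{-itH_N/\hbar}-S(\tau)^J\|\le C_rJ\frac N\hbar(KP\tau)^{r+1}\le C_rN^{A+8-\eta(r+1)}.
\]
We fix $r$ so large that this is at most $N^{-B}$.

It remains to decompose $S(\tau)^J$, which we do exactly. Each factor $e^{\tau a_lX}$ is a product unitary. Define the commuting multiplication operators $\mathsf c_k=\overline{\cos(k\cdot x)}$ and $\mathsf s_k=\overline{\sin(k\cdot x)}$, with values in $[-1,1]$. Then
\[
e^{\tau b_lY}=\big(e^{-i\tau b_lV/\hbar}\big)^{\otimes N}\prod_{|k|\le K}e^{-i\lambda_k\mathsf c_k^2}e^{-i\lambda_k\mathsf s_k^2},\qquad\lambda_k=\frac{\tau b_lN\hat W_k}{2\hbar},
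\]
and $|\lambda_k|\le CN^{A+1}$.

Fix $\zeta\in C_c^\infty(\R)$ equal to one on $[-1,1]$. By Fourier inversion,
\[
\zeta(u)e^{-i\lambda u^2}=\int_\R e^{iyu}\nu_\lambda(y)\,dy,\qquad\|\nu_\lambda\|_{L^1}\le C\|\zeta(u) e^{-i\lambda u^2}\|_{H^1}\le C(1+|\lambda|).
\]
Therefore
\[
e^{-i\lambda\mathsf c_k^2}=\int_\R\big(e^{iy\cos(k\cdot x)/N}\big)^{\otimes N}\nu_\lambda(y)\,dy,
\]
and likewise for $\mathsf s_k$. We insert these identities into $S(\tau)^J$. Products of product unitaries are product unitaries. There are at most $CJK^d$ integration variables, and each contributes a factor at most $CN^{A+1}$ to $\|\nu\|_{L^1}$.
\end{proof}

\subsection{Growth of momenta}

In case (b) we need a bound for the fastest particle. The point is that the energy of one particle changes at a rate controlled by the \emph{mean} speed of the others. We write $\ip\xi=(1+|\xi|^2)^{1/2}$.

\begin{lemma}\label{lem:mom}
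In case (b), let $\psi=\Pi^{\otimes N}\psi$ be a unit vector and let $\psi_t=e^{-itH_N/\hbar}\psi$. For every $j$, every integer $m\ge1$ and every $t\ge0$,
\[
\|\ip{p_j}^m\psi_t\|^2\le C_m(1+t)^m .
\]
\end{lemma}

\begin{proof}
Take $j=1$. The vector $\psi_t$ is smooth, which justifies the computations below. Let $\Tc=\frac1N\sum_l\ip{p_l}^2$ and $w_s=\ip{p_1}^s$.

Call a function $b=\sum_{\mathbf k\in\Z^{dN}}\beta_{\mathbf k}e^{i\mathbf k\cdot\mathbf x}$ \emph{regular} if $\sum|\beta_{\mathbf k}|\ip{\mathbf k}^s\le C_s$ for all $s$, uniformly in $N$. The shift $\mathbf p\mapsto\mathbf p+\hbar\mathbf k$ changes $\ip{p_l}^2$ and $\Tc$ by a factor at most $2\ip{\mathbf k}^2$. Hence, for regular $b$ and real $s,s'$,
\begin{equation}\label{eq:peetre}
\|wbw^{-1}\|\le C_{s,s'}\qquad\text{if }w=w_s\Tc^{s'}\text{ or }w=w_s\ip{p_l}^{s'}.
\end{equation}

The operator $E=1+2H_N/N=\Tc+2\Bc$ is conserved, and $\Bc$ is regular. Expanding $E^m$ and using \eqref{eq:peetre}, we find for smooth $\phi$ that
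\[
\|(E^m-\Tc^m)\phi\|\le C\|\Tc^{m-1}\phi\|\le\tfrac12\|\Tc^m\phi\|+C\|\phi\| .
\]
It follows that
\begin{equation}\label{eq:Tm}
\sup_t\|\Tc^m\psi_t\|\le C_m .
\end{equation}

Next let $h=\ip{p_1}^2+2V(x_1)+\frac2N\sum_{l\ne1}W(x_1-x_l)$. The operator $H_N-h/2$ is the sum of $\sum_{l\ne1}|p_l|^2/2$ and a function of $x_2,\dots,x_N$. Thus
\[
Q:=\frac i\hbar[H_N,h]=-\frac1N\sum_{l\ne1}\big(p_l\cdot\nabla W(x_1-x_l)+\nabla W(x_1-x_l)\cdot p_l\big).
\]
By \eqref{eq:peetre} and the Cauchy--Schwarz inequality in $l$,
\[
\|w_sQ\phi\|\le C\|w_s\Tc^{1/2}\phi\|,\qquad\|w_s\Tc^{s'}h\phi\|\le C\|w_{s+2}\Tc^{s'}\phi\| .
\]
If $a+b=m-1$, these bounds give $\|w_{1-m}h^aQh^b\phi\|\le C\|w_{m-1}\Tc^{1/2}\phi\|$.

Set $y(t)=\|w_m\psi_t\|^2$. Since $w_s$ and $\Tc$ commute, H\"older's inequality and \eqref{eq:Tm} give
\[
\Big|\frac d{dt}\ip{\psi_t,h^m\psi_t}\Big|\le\sum_{a+b=m-1}|\ip{\psi_t,h^aQh^b\psi_t}|\le C\|w_{m-1}\Tc^{1/2}\psi_t\|^2\le Cy(t)^{1-1/m}.
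\]
Expanding $h^m$ also gives $|\ip{\psi_t,h^m\psi_t}-y(t)|\le C\|w_{m-1}\psi_t\|^2\le y(t)/2+C$. Hence $y(t)\le C+C\int_0^ty^{1-1/m}$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dec}]
We may assume $\ep\le1$. Let $\eta=\ep/(d+4)$.

In case (a), take $K=N^\eta$ and $P=1$. Removing the frequencies $|k|>K$ from $V$ and $W$ changes them by $O(K^{-m})$ in the supremum norm, for every $m$. By Duhamel's formula, the propagator changes by $O(tN\hbar^{-1}K^{-m})$, which is smaller than any power of $N$. Proposition \ref{prop:band}, used with $B+1$, gives the result.

In case (c), take $K=K_NN^\eta$ and $P=K_N$, and truncate only $V$. Since $\sum_k\hat W_k\le CK_N$, condition \eqref{eq:KP} holds. The logarithm of the weight is at most $C(1+t)K_N^5N^{5\eta}\log N\le N^\ep\Lambda(t)$.

In case (b), take $K=N^\eta$ and $P=N^\eta(1+t)^{1/2}$. Fix a real $\omega_1\in C_c^\infty(\R^d)$ equal to $|\xi|^2/2$ on the unit ball, and set $\omega_P(\xi)=P^2\omega_1(\xi/P)$. Then $\omega_P$ satisfies \eqref{eq:KP}, and $|\omega-\omega_P|\le CP^{2-m}\ip\xi^m$ for $m\ge2$. Let $H_N'$ be the Hamiltonian with kinetic energy $\omega_P$. For a unit vector $\psi=\Pi^{\otimes N}\psi$, Lemma \ref{lem:mom} gives
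\[
\|(e^{-itH_N/\hbar}-e^{-itH_N'/\hbar})\psi\|\le\frac1\hbar\int_0^t\|(H_N-H_N')\psi_s\|\,ds\le C_m\frac{tNP^2}\hbar N^{-\eta m}.
\]
This is smaller than any power of $N$. We now treat $H_N'$ as in case (a). The logarithm of the weight is at most $C(1+t)^{3/2}N^{(d+3)\eta}\log N\le N^\ep\Lambda(t)$.
\end{proof}

\section{The Casimir inequalities}\label{sec:cas}

\subsection{Persistence up to the collisional time}

\begin{proof}[Proof of Theorem \ref{thm:cas}]
Write $\delta=\delta_N(t)$. If $\delta\ge2$, take $g=f_0$. We may therefore assume $\delta<2$, which forces $t\le N$ for large $N$.

Let $\Ec\subset\D^N$ be the set of configurations whose empirical measure $\mu$ satisfies
\[
\inf_{g\in\Kc(f_0)}\max_m|\ip{\phi_m,\mu-g}|\ge\delta .
\]
The left side is a continuous function of the numbers $\ip{\phi_m,\mu}$, so $\Ec$ is measurable. Lemma \ref{lem:prod} and a union bound over $m$ show that, for \emph{every} unitary $U$,
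\begin{equation}\label{eq:PU}
\PP_U(\Ec)\le2N^2e^{-N\delta^2/4}=2N^2e^{-N^\ep\Lambda(t)/4}.
\end{equation}

Let $T=(2\pi\hbar)^{-dN}\int_\Ec|\varphi_Z\rangle\langle\varphi_Z|\,dZ$, so that $0\le T\le1$. In terms of the Hilbert--Schmidt norm,
\[
\PP(Z\in\Ec)^{1/2}=\|T^{1/2}e^{-itH_N/\hbar}\Gamma_N^{1/2}\|_{HS},\qquad\PP_U(\Ec)^{1/2}=\|T^{1/2}U^{\otimes N}\Gamma_N^{1/2}\|_{HS}.
\]
By Lemma \ref{lem:adm}, $\Gamma_N^{1/2}=\Pi^{\otimes N}\Gamma_N^{1/2}$. We apply Theorem \ref{thm:dec} with $\ep/2$. The triangle inequality and \eqref{eq:PU} give
\[
\PP(Z\in\Ec)^{1/2}\le N^{-B}+\|\nu\|_{L^1}\sup_U\PP_U(\Ec)^{1/2}\le N^{-B}+2N\exp\Big(\big(N^{\ep/2}-\tfrac18N^\ep\big)\Lambda(t)\Big).
\]
Since $\Lambda\ge1$, the right side is at most $N^{-B/2}$ for large $N$.
\end{proof}

\subsection{Failure at the collisional time}

The example is a gas of oscillators. Those with equal frequencies exchange energy through the mean field on the time scale $N$. We show that this pushes the phase space density above its initial maximum.

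\begin{proof}[Proof of Proposition \ref{prop:sharp}]
In this proof, positions are written $(x,y)$ and momenta $(p,\eta)$. Choose $\omega$ as in (a) with $\omega=\eta^2p^2/2$ on $[-3,3]^2$. Choose $V=W$ even, independent of $y$, and equal to $x^2/4$ for $|x|\le2$. Each $\eta_j$ is conserved. As long as all $|x_j|,|p_j|\le1$ and $|\eta_j|\le 3$, the classical Hamiltonian and equations of motion are
\begin{equation}\label{eq:osc}
\frac12\sum_j|u_j|^2-\frac N4\bar x^2,\qquad\dot u_j=-i\eta_j\Big(u_j-\frac{\bar x}2\Big),
\end{equation}
where $u_j=x_j+i\eta_jp_j$ and $\bar x=\frac1N\sum_lx_l$. By conservation of energy, this real-linear flow on $\mathbb C^N$ has norm at most $\sqrt2$.

Let $\varrho=1/N$ and $\Omega_m=1+m/N$ for $0\le m<N$. Let $f_0$ be the uniform probability density on
\[
\Sigma=\Big\{|u|\le\varrho,\quad\eta\in\bigcup_m[\Omega_m,\Omega_m(1+N^{-10})]\Big\},
\]
and let $\phi=(1-|u|^2/\varrho^2)\mathbf 1_\Sigma$. Under $f_0$, the index $m$ is uniform, and $u$ is uniform in the disc and independent of $\eta$. Every $g\in\Kc(f_0)$ satisfies $g\le\|f_0\|_\infty$. Hence
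\[
\sup_{g\in\Kc(f_0)}\ip{\phi,g}=\ip{\phi,f_0}=\tfrac12 .
\]
In Steps 1 and 2 we study \eqref{eq:osc} with independent data of law $f_0$, after rounding each $\eta_j$ down to its $\Omega_m$.

\emph{Step 1: the response of one oscillator.} We have
\[
e^{i\eta_1t}u_1(t)=u_1(0)+\frac{i\eta_1}2\int_0^te^{i\eta_1s}\bar x(s)\,ds .
\]
Let $M_tw$ be the integral term for the initial datum $(w,0,\dots,0)$. Then $M_t$ is a real-linear map on $\mathbb C$. It depends only on the frequencies, and $\|M_t\|\le3$.

Take $w=1$, and let $L(z)=\int_0^\infty e^{-zs}\bar x(s)\,ds$. The equations $\ddot x_j=-\eta_j^2(x_j-\bar x/2)$ give
\[
D(z)L(z)=\frac z{N(z^2+\eta_1^2)},\qquad D(z)=1-\frac1{2N}\sum_j\frac{\eta_j^2}{z^2+\eta_j^2}.
\]
At $z=1/N-i\eta_1$, the right side of the first identity has modulus at least $1/2$. Therefore
\begin{equation}\label{eq:lap}
\frac1N\int_0^\infty e^{-t/N}\|M_t\|\,dt\ge\frac{\eta_1}2|L(z)|\ge\frac1{4|D(z)|}.
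\end{equation}
For this $z$ and $n_j=N(\eta_j-\eta_1)$,
\[
\frac{\eta_j^2}{N(z^2+\eta_j^2)}=\frac{\eta_1}{2(n_j-i)}+O(N^{-1}).
\]
Condition on a value $\eta_1\in[5/4,7/4]$. The $n_j$ with $j\ge2$ are independent and uniform on $N$ consecutive integers, which include those in $[-N/5,N/5]$. So $1/(n_j-i)$ has mean and second moment $O(1/N)$, and $D(z)$ has bounded second moment.

The probability that at least two other particles have frequency $\eta_1$ tends to $1-2/e$. By Chebyshev's inequality, with probability at least $c$ this happens and also $|D(z)|\le C$. On this event, \eqref{eq:lap} and $\|M_t\|\le3$ give $\int_0^{C'N}\|M_t\|\,dt\ge cN$ for a large constant $C'$. Averaging, we find a deterministic time $t\le C'N$ such that, with probability at least $c_1>0$,
\begin{equation}\label{eq:event}
\|M_t\|\ge c_1\quad\text{and at least two other particles have frequency }\eta_1 .
\end{equation}

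\emph{Step 2: the density increases.} Fix frequencies satisfying \eqref{eq:event}, say with $\eta_1=\eta_2=\eta_3$. By symmetry,
\[
e^{i\eta_1t}u_1(t)=v+v',\qquad v=u_1(0)+M_t\big(u_1(0)+u_2(0)+u_3(0)\big),
\]
where $v'$ is centered and independent of $v$. Choose a unit vector $w$ with $|M_tw|=\|M_t\|$. If $u_2(0)=u_3(0)=\varrho w$ and $u_1(0)=\varrho M_tw/\|M_t\|$, then
\[
|v|\ge\varrho(1+2\|M_t\|-\|M_t\|)\ge\varrho(1+c_1).
\]
Since $\|M_t\|\le3$, it follows that $|v|\ge\varrho(1+c_1/2)$ with probability bounded below. Jensen's inequality in $v'$, followed by an average over the frequencies, gives
\[
\E\big(|u_1(t)|^2/\varrho^2-1\big)_+\ge c_2>0 .
\]

On the other hand, $\sqrt N\bar x(t)$ is a linear form of norm at most $\sqrt2$ in the initial data, so $\E N\bar x(t)^2\le\varrho^2$. Conservation of energy and exchangeability give $\E|u_1(t)|^2\le\varrho^2(1/2+1/N)$. Since $(1-a)_+=1-a+(a-1)_+$, we obtain
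\begin{equation}\label{eq:classical}
\E\big(1-|u_1(t)|^2/\varrho^2\big)_+\ge\tfrac12+c_2-\tfrac1N .
\end{equation}

\emph{Step 3: the quantum system.} Classical solutions satisfy $\sum_j|u_j|^2\le2/N$, so they stay deep inside the quadratic region. By Duhamel's formula, changing the frequencies by $O(N^{-10})$ changes $u(t)$ by $O(N^{-9})=o(\varrho)$.

The state $\gamma^{\otimes N}$ is the average of the pure states $\varphi_Z$ over $Z$ with law $f_0^{\otimes N}$. Fix $Z$. The momenta conjugate to the $y_j$ commute with $H_N$. By \eqref{eq:mom}, they lie within $N^{-40}$ of the $\eta_j$, except on a component of norm $O(N^{-\infty})$. Fix such values. What remains of $\varphi_Z$ is a product of wave packets in $x_1,\dots,x_N$. We cut it off smoothly to $\{|x_j|\le1\text{ for all }j\}$, at a cost $O(N^{-\infty})$, and evolve it on $\R^N$ with the quantization of \eqref{eq:osc}.

The Heisenberg equations coincide with the classical linear equations, whose flow is uniformly bounded. Consider any product of $m$ of the operators $x_j-x_j(s)$ and $p_j-p_j(s)$, centered at the classical solution. By \eqref{eq:mom}, it maps the state at time $s$ to a vector of norm $O_m((N\hbar)^{m/2})$. The state and its derivatives are therefore $O(N^{-\infty})$ wherever some $|x_j|$ or $|p_j|$ exceeds $1/2$. Cutting off again gives a solution of the Schr\"odinger equation on the torus up to $O(N^{-\infty})$. By Duhamel's formula, it differs from the exact solution by $O(N^{-\infty})$ up to time $C'N$.

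By \eqref{eq:Op}, with probability $1-o(1)$ the measured value of $u_1$ is within $o(\varrho)$ of the classical one, and the measured $\eta_1$ lies in its initial interval. Thus \eqref{eq:classical} gives $\E\ip{\phi,\mu_N^t}\ge1/2+c_2-o(1)$.
\end{proof}

\section{Hamiltonian flows near equilibria}\label{sec:flows}

\subsection{Conservation of energy}

\begin{lemma}\label{lem:en}
If $\Gamma_N$ is admissible for $f_0$, then for all $t$,
\[
|\E\,\Hc(\mu_N^t)-\Hc(f_0)|\le C\hbar\Big(1+\sum_k|k|^2|\hat W_k|\Big)+C\Big(1+\sum_k|\hat W_k|\Big)\sqrt{\frac{\log N}N}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Op}, $\E\,\Hc(\mu_N^t)=N^{-1}\Tr[\tilde H_N\Gamma_N^t]$. Here $\tilde H_N$ is obtained from $H_N$ by replacing $\omega$, $V$ and the off-diagonal terms $W$ with $\omega*\sigma_2$, $V*\sigma_1$ and $W*\sigma_1*\sigma_1$. We have $\|\tilde H_N-H_N\|\le CN\hbar(1+\|\nabla^2W\|_\infty)$, and $H_N$ is conserved. It is therefore enough to treat $t=0$.

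Let $I$ be the identity on $\h$. Both $\mu_N^0$ and $f_I$ are supported in a fixed compact set. For $\phi$ bounded on this set, Lemma \ref{lem:prod} gives
\[
\E|\ip{\phi,\mu_N^0-f_I}|\le C\|\phi\|_\infty\sqrt{\log N/N}.
\]
By \eqref{eq:Op} and \eqref{eq:exp}, $|\ip{\phi,f_I-f_0}|$ is $O(\hbar)$ for $\phi=\omega$ or $\phi=V$, and is $O(\hbar|k|^2)$ for $\phi=e^{ik\cdot q}$. We insert these bounds into
\[
\Hc(\mu)=\ip{\omega+V,\mu}+\frac12\sum_k\hat W_k|\ip{e^{ik\cdot q},\mu}|^2 .\qedhere
\]
\end{proof}

\subsection{Arnold-stable equilibria}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Take any times $t_N\le N^\kappa$, and write $\mu_N=\mu_N^{t_N}$. For small $\ep$ we have $\delta_N(t_N)\to0$. Theorem \ref{thm:cas}, applied to $\theta_1,\dots,\theta_N$, and Lemma \ref{lem:en} give
\begin{equation}\label{eq:two}
\ds(\mu_N,\Kc(f_{0,N}))\to0\ \text{ in probability},\qquad\E\,\Hc(\mu_N)\to\Hc(f_*).
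\end{equation}

The functional $\Hc$ is bounded below and has narrowly compact sublevel sets. The laws of the $\mu_N$ are therefore tight. Given any subsequence, we pass to a further one and use Skorokhod's representation. We may then assume that, almost surely, $\mu_N\to\mu$ narrowly and there are $g_N\in\Kc(f_{0,N})$ with $g_N\to\mu$ narrowly.

Since $f_{0,N}\to f_*$ in $L^1$, the inequalities \eqref{eq:K} make $(g_N)$ uniformly integrable. Hence $\mu$ has a density, and $g_N\to\mu$ weakly in $L^1$. The functionals $\int(g-s)_+$ are weakly lower semicontinuous, so $\mu\in\Kc(f_*)$. In particular, $\Hc(\mu)\ge\Hc(f_*)$ almost surely.

Fatou's lemma and \eqref{eq:two} give $\E\,\Hc(\mu)\le\Hc(f_*)$. Thus $\mu\in\mathcal S$ almost surely, and $\E\,\ds(\mu_N,\mathcal S)\to0$ along the subsequence. The subsequence and the times were arbitrary.
\end{proof}

\subsection{Rates for repulsive interactions}

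\begin{proof}[Proof of Theorem \ref{thm:rate}]
Let $\ell$ be the Lipschitz constant of $F$. Choose $e_0$ with $F(e_0)=0$, and put $\tilde e=\min(e,e_0)$. Then $\tilde e$ is bounded and $f_0=F(\tilde e)$.

We first recall the energy--Casimir estimate
\begin{equation}\label{eq:coer}
\|g-f_0\|_{L^1}^2\le C\ip{\tilde e,g-f_0}\qquad\text{for all }g\in\Kc(f_0).
\end{equation}
For $0<u\le\|f_0\|_\infty$, let $F^{-1}(u)$ be the largest solution of $F(s)=u$, and put $G(v)=-\int_0^vF^{-1}(u)\,du$. The function $G$ is convex and Lipschitz, with $G(0)=0$. Hence $\int G(g)\le\int G(f_0)$ by \eqref{eq:K}. Since $F$ is nonincreasing and $\ell$-Lipschitz, we have pointwise
\[
G(g)-G(f_0)+\tilde e\,(g-f_0)=\int_{f_0}^g\big(\tilde e-F^{-1}(u)\big)\,du\ge\frac{(g-f_0)^2}{2\ell}.
\]
Integration gives $\|g-f_0\|_{L^2}^2\le2\ell\ip{\tilde e,g-f_0}$. Also $\|g-f_0\|_{L^1}=2\int(f_0-g)_+\le C\|g-f_0\|_{L^2}$, because $f_0$ has compact support. This proves \eqref{eq:coer}.

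We may assume that $\delta=\delta_N(t)\le1$. Let $\Xi=\ip{\tilde e,\mu_N^t-f_0}$, which is a bounded random variable. We have $\tilde e\le e$, with equality where $f_0>0$. Since $\hat W_k\ge0$ for $k\ne0$,
\[
\Xi\le\ip{e,\mu_N^t-f_0}\le\Hc(\mu_N^t)-\Hc(f_0)+2\|(W_\infty-W)*\rho_0\|_\infty .
\]
The last term vanishes in cases (a) and (b). In case (c), it is at most $CK_N^{-1/2}\|\rho_0\|_{L^2}$ by the Cauchy--Schwarz inequality; moreover, $\sum\hat W_k\le CK_N$ and $\sum|k|^2\hat W_k\le CK_N^3$. In all cases, Lemma \ref{lem:en} gives $\E\,\Xi\le C(r_N+\delta)$.

Apply Theorem \ref{thm:cas} with $B=1$ to $\phi$ and a multiple of $\tilde e$. Outside an event of probability $1/N\le\delta$, there is a $g\in\Kc(f_0)$ with $|\ip{\phi,\mu_N^t-g}|\le\delta$ and $\ip{\tilde e,g-f_0}\le\Xi+C\delta$. For such outcomes, \eqref{eq:coer} gives
\[
|\ip{\phi,\mu_N^t-f_0}|^2\le2\delta^2+C(\Xi+C\delta).
\]
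Both $\Xi$ and the left side are bounded on the exceptional event. Taking expectations, we conclude that $\E|\ip{\phi,\mu_N^t-f_0}|^2\le C(r_N+\delta)$.
\end{proof}

\subsection{Newtonian dynamics}

\begin{proof}[Proof of Proposition \ref{prop:newton}]
Put $T=1+t_N$. Conservation of energy bounds $\frac1N\sum_l|\xi_l|^2$. Therefore
\[
\frac d{dt}\Big(\frac{|\xi_j|^2}2+V(q_j)+\frac1N\sum_lW(q_j-q_l)\Big)=-\frac1N\sum_l\nabla W(q_j-q_l)\cdot\xi_l=O(1),
\]
and all speeds are at most $P=C\sqrt T$ on $[0,t_N]$.

We apply Cauchy's existence theorem in the supremum norm. The solution extends holomorphically to a disc of radius $c/P$ around each time in $[0,t_N]$, with $|\operatorname{Im}q_j|\le1$. The force field has finitely many Fourier coefficients, and they are bounded holomorphic functions on these discs. Let $L\ge1$. On each of $CTP$ time intervals, truncate their Taylor series at order $CL$ and round the rescaled coefficients to precision $e^{-CL}$. This produces a deterministic family of at most $\exp(CTPL^2)$ real force fields, one of which is uniformly within $e^{-L}$ of the true field.

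Take $L=C_1T+\log N$ with $C_1$ large. The true field is uniformly Lipschitz in $q$. By Gr\"onwall's inequality, every particle at time $t_N$ is within $1/N$ of its image under the flow of the approximating field. Each flow in the family preserves volume, so it maps the initial points to independent points with a density in $\Kc(f_{0,N})$. For fixed $\delta>0$ and large $N$, Hoeffding's inequality for finitely many $\theta_m$ and a union bound give
\[
\PP\big(\ds(\mu_N^{t_N},\Kc(f_{0,N}))>\delta\big)\le C_\delta\exp\big(CT^{3/2}(T+\log N)^2-c_\delta N\big)\to0 .
\]
Finally, $\E\,\Hc(\mu_N^t)=\Hc(f_{0,N})+O(1/N)$. So \eqref{eq:two} holds when $f_{0,N}\to f_*$, and the rest of the proof of Theorem \ref{thm:stab} applies unchanged.
\end{proof}

\begin{table}[ht]
\small\centering
\begin{tabular}{ll}
\textbf{Symbol}&\textbf{Meaning}\\\hline
$\D$, $\h$&phase space $\T^d\times\R^d$, one-particle space $L^2(\T^d)$\\
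$\Hc$, $H_N$&Vlasov energy, $N$-particle Hamiltonian \eqref{eq:HN}\\
$\Kc(f_0)$&densities obeying the Casimir inequalities \eqref{eq:K}\\
$\varphi_z$, $\Op$, $\gamma$&coherent state, Toeplitz quantization, quantization of $f_0$\\
$\mu_N^t$, $\ds$&empirical measure under \eqref{eq:hus}, metric for narrow convergence\\
$\Lambda(t)$, $\delta_N(t)$&growth function of cases (a)--(c), error \eqref{eq:delta}\\
$\bar a$, $\{\cdot,\cdot\}_N$&average $\frac1N\sum_ja_j$, bracket $\frac N{i\hbar}[\cdot,\cdot]$
\end{tabular}
\caption{Notation}
\end{table}

\end{document}
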